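\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\PP}{\mathbb P}

\title{Reed's conjecture holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reed conjectured in 1998 that every graph with maximum degree $\Delta$ and
clique number $\omega$ has chromatic number at most
$\lceil(\Delta+1+\omega)/2\rceil$. We prove that
\[
 \chi\le\frac{\Delta+1+\omega}{2}+O\bigl(\Delta^{3/4}\log^{1/4}\Delta\bigr).
\]
The best previous bound of this form for large $\Delta$ was
$\lceil0.881(\Delta+1)+0.119\,\omega\rceil$. We also prove King's local
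strengthening of the conjecture asymptotically. The proof moves the uncoloured
vertices of a maximum partial colouring along short random walks until they
induce a graph of small maximum degree.
\end{abstract}
\maketitle

\section{Introduction}

All graphs are finite and simple, and logarithms are natural. We write $\chi$,
$\omega$ and $\Delta$ for the chromatic number, clique number and maximum
degree. For a vertex $v$, let $N(v)$ be its neighbourhood, $d(v)$ its degree,
and $\omega(v)$ the order of a largest clique containing it.

Greedy colouring gives $\chi\le\Delta+1$. How many colours can be saved if the
clique number falls short of $\Delta+1$ by $k$? Brooks' theorem \cite{Brooks}
says that $k=1$ saves one colour when $\Delta\ge3$. The Borodin--Kostochka
conjecture \cite{BK} says that $k=2$ saves two when $\Delta\ge9$. Reed
\cite{Reed99} proved this for large $\Delta$, and Chen \cite{Chen} recently
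proved it for $\Delta\ge750$. For general $k$, Reed \cite{Reed98} conjectured
that $\lfloor k/2\rfloor$ colours can always be saved, that is,
\begin{equation}\label{eq:reed}
 \chi\le\left\lceil\frac{\Delta+1+\omega}{2}\right\rceil .
\end{equation}
This would be tight for every $k$. Replacing each vertex of a five-cycle by a
clique of order $k$ gives a graph with $\Delta+1=3k$, $\omega=2k$ and
$\chi=\lceil5k/2\rceil$.

\subsection*{Previous results}
Reed \cite{Reed98} proved \eqref{eq:reed} when $\Delta$ is large and
$\omega\ge(1-\varepsilon_0)\Delta$, for a very small absolute constant
$\varepsilon_0>0$. He deduced that there is a constant $\zeta>0$ such that
\begin{equation}\label{eq:zeta}
 \chi\le\lceil(1-\zeta)(\Delta+1)+\zeta\omega\rceil
 \qquad\text{whenever $\Delta$ is sufficiently large.}
\end{equation}
The conjecture corresponds to $\zeta=1/2$. King and Reed \cite{KR} obtained
$\zeta=1/130000$, Bonamy, Perrett and Postle \cite{BPP} obtained $1/26$, and
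Delcourt and Postle \cite{DP} announced $1/13$. The best previous value known
to us is $\zeta=0.119$, due to Hurley, de Joannis de Verclos and Kang
\cite{HJK}.

At the other end of the range, Davies, Kang, Pirot and Sereni \cite{DKPS}
proved \eqref{eq:reed} for large $\Delta$ when $\omega\le\Delta^{c}$ with
$c<1/100$. The conjecture is also known for the fractional chromatic number
\cite[Chapter~21]{MR}. King \cite{KingThesis} proposed the local strengthening
$\chi\le\max_v\lceil(d(v)+1+\omega(v))/2\rceil$. Kelly and Postle \cite{KP}
proved a version of it with a small constant in place of $1/2$, for graphs of
large maximum degree whose clique number is not too close to $\Delta$.

\subsection*{New results}
We prove both conjectures up to a term of lower order.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every graph satisfies
\[
 \chi\le\frac{\Delta+1+\omega}{2}+C\,k^{3/4}\log^{1/4}(k+2),
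 \qquad\text{where }k=\Delta+1-\omega .
\]
In particular, $\chi\le(\Delta+\omega)/2+o(\Delta)$.
\end{theorem}

Thus a clique deficit of $k$ always saves $(1/2-o(1))k$ colours, whatever the
maximum degree. By the example above, the constant $1/2$ is best possible.

\begin{corollary}\label{cor:zeta}
Statement \eqref{eq:zeta} holds for every $\zeta<1/2$.
\end{corollary}

\begin{theorem}\label{thm:local}
Every graph of sufficiently large maximum degree $\Delta$ satisfies
\[
 \chi\le\max_v\frac{d(v)+\omega(v)}{2}+5\,\Delta^{6/7}\log^{1/7}\Delta .
\]
\end{theorem}

Because of the error terms, these results do not settle the exact inequality
\eqref{eq:reed} or the remaining cases of the Borodin--Kostochka conjecture.

\subsection*{The method}
Take $q$ slightly larger than $(\Delta+\omega)/2$, and properly colour as many
vertices as possible with $q$ colours. Call the uncoloured vertices
\emph{holes}. A hole sees every colour, so it sees at least $2q-\Delta>\omega$
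colours exactly once. It can take any one of these colours from the neighbour
that has it, and that neighbour becomes a hole. In this way each hole can
perform a random walk.

Two holes that can move to the same vertex must be adjacent, since otherwise
both could take its colour. So, roughly, there are more than $\omega$ ways to
leave a vertex and at most $\omega$ ways to arrive at one, and the expected
density of holes decreases geometrically. After a few steps the holes induce a
graph of small maximum degree, and a few new colours complete the colouring.

The main difficulty is that the walks of different holes interfere. Two
adjacent holes cannot both take the same colour, so the two vertices to which
they would move need not be reachable at the same time. For this reason we
bound the weight of every \emph{bundle} of mutually exclusive walks, and not
just the weight of the walks ending at one vertex (Lemma~\ref{lem:bundle}).

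Several ingredients are classical. Exchanging one vertex of a stable set for
two nonadjacent vertices underlies Fajtlowicz's bound on the independence
number \cite{Faj} and the fractional form of Reed's conjecture \cite{MR}.
Moving an uncoloured element along a path is familiar from proofs of Brooks'
and Vizing's theorems. Lemma~\ref{lem:select} is a local lemma argument in the
style of Rosenfeld \cite{Ros} and of Wanless and Wood \cite{WW}. The passage
from an error term in $\Delta$ to one in $k$ uses a theorem of King
\cite{KingHit}, as in \cite{KR}.

\subsection*{The main proposition}
Both theorems follow from the next statement. Its proof, in
Sections~\ref{sec:chains}--\ref{sec:select}, uses no outside results.

\begin{proposition}\label{prop:main}
Let $\Delta$ be a positive integer, and let $1\le\rho\le\Delta$ and
$0<\delta<1$. Put
\[
 \lambda=\frac{\Delta}{\rho},\qquad
 t=\left\lceil\frac{\log(48\lambda)}{\delta}\right\rceil+1,\qquad
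 D=\left\lceil\frac{96\lambda^2}{\delta}\right\rceil,
\]
and suppose that
\begin{equation}\label{eq:param}
 2^D\ge4\Delta\qquad\text{and}\qquad 80\,tD\lambda\le\delta\rho .
\end{equation}
Let $G$ be a graph of maximum degree at most $\Delta$. Let $q$ be a positive
integer such that the numbers $r(v)=2q-d(v)-t$ satisfy
\begin{equation}\label{eq:r}
 r(v)\ge\rho\qquad\text{and}\qquad\omega(v)\le(1-\delta)\,r(v)
 \qquad\text{for all }v\in V(G).
\end{equation}
Then $\chi(G)\le q+D+1$.
\end{proposition}

Here $t$ is the length of the walks, and $D$ bounds the final degree among the
holes. Since $\lambda\ge1$, $\delta<1$ and $\log48<4$, we have
\begin{equation}\label{eq:tD}
 (1-\delta)^{t-1}\le\frac1{48\lambda},\qquad
 t\le\frac{6+\log\lambda}{\delta}\le\frac{6\lambda}{\delta},\qquad
 D\le\frac{97\lambda^2}{\delta}.
\end{equation}
We assume the hypotheses of Proposition~\ref{prop:main} throughout
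Sections~\ref{sec:chains}--\ref{sec:select}.

\section{Chains in a maximum partial colouring}\label{sec:chains}

A \emph{partial colouring} is a proper colouring of an induced subgraph of $G$
with colours from $\{1,\dots,q\}$. It is \emph{maximum} if no partial
colouring has more coloured vertices. Its uncoloured vertices are its
\emph{holes}. Fix a maximum partial colouring $\varphi$. All the following
definitions refer to this fixed colouring.

An \emph{arc} $v\to z$ is an ordered pair of adjacent vertices such that $z$
is coloured and no other neighbour of $v$ has colour $\varphi(z)$. The vertex
$v$ may be coloured or not. The \emph{colour} of the arc is $\varphi(z)$. At
most one arc of each colour leaves any vertex.

A \emph{chain} of length $j\ge0$ is a sequence $P=(v_0,\dots,v_j)$ such that
$v_0$ is a hole and $v_0\to v_1,\ \dots,\ v_{j-1}\to v_j$ are arcs of pairwise
distinct colours. The vertices of a chain are distinct. We call $v_0$ its
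\emph{root} and $v_j$ its \emph{end}. If $j\ge1$, we write
$P^-=(v_0,\dots,v_{j-1})$ and call $P$ the \emph{extension of $P^-$ by the
colour} $\varphi(v_j)$. A chain has at most one extension by each colour. To
\emph{shift} $P$ is to give $v_{i-1}$ the colour $\varphi(v_i)$ for
$1\le i\le j$, and to leave $v_j$ uncoloured.

Two arcs $v\to z$ and $v'\to z'$ \emph{clash} if they have the same colour and
either $z=z'$ or $vv'\in E(G)$. Two chains are \emph{compatible} if their
roots differ and no arc of one clashes with an arc of the other. In
particular, no chain is compatible with itself.

\begin{lemma}\label{lem:shift}
Pairwise compatible chains are vertex-disjoint. Shifting all of them gives a
maximum partial colouring in which their ends are holes. If a colour occurs on
none of their arcs, then its colour class is unchanged.
\end{lemma}

\begin{proof}
Suppose two of the chains share a vertex. If it is a hole, it is the root of
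both. If it is coloured, both chains contain an arc into it, and these arcs
clash. So the chains are disjoint.

We check that the new colouring is proper. Suppose that $v$ receives colour
$a$ through the arc $v\to z$, and that a neighbour $y$ of $v$ also has colour
$a$ afterwards. If $y$ received its colour through an arc, then this is a
second arc of colour $a$, and it clashes with $v\to z$. This is impossible
both within one chain and between two compatible chains. So $y$ lies on none
of the chains. Then $y\ne z$ and $\varphi(y)=a$, contrary to the definition of
the arc $v\to z$.

Each chain contains exactly one uncoloured vertex before and after the shift,
so the new colouring is maximum. The last assertion is immediate.
\end{proof}

\begin{lemma}\label{lem:extend}
A chain of length less than $t$ with end $v$ has at least $r(v)$ extensions.
\end{lemma}

\begin{proof}
Shift the chain. Now $v$ is a hole of a maximum partial colouring, so all $q$
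colours appear on $N(v)$. If $s$ of them appear exactly once, then
$s+2(q-s)\le d(v)$, so $s\ge2q-d(v)$. At least $2q-d(v)-t=r(v)$ of these $s$
colours occur on no arc of the chain. Their classes are the same as in
$\varphi$, so each is the colour of an arc leaving $v$, and this arc extends
the chain.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $P$ and $Q$ be compatible chains. If their extensions by some colour $a$
both exist and are not compatible, then the ends of $P$ and $Q$ are adjacent.
\end{lemma}

\begin{proof}
Let the two new arcs be $v\to z$ and $v'\to z'$. No arc of $P$ or $Q$ has
colour $a$, so the two new arcs must clash with each other. Suppose that
$vv'\notin E(G)$. Then $z=z'$.

Shift $P$ and $Q$. By Lemma~\ref{lem:shift} we obtain a maximum partial
colouring in which $v$ and $v'$ are distinct holes, and $z$ is still the only
neighbour of colour $a$ of either. Uncolour $z$, and give colour $a$ to both
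$v$ and $v'$. This partial colouring has one more coloured vertex, a
contradiction.
\end{proof}

\section{Random chains spread out}\label{sec:spread}

Keep $\varphi$ fixed, and let $U$ be a set of holes such that
\begin{equation}\label{eq:U}
 |N(v)\cap U|\le D+1\qquad\text{for all }v\in V(G).
\end{equation}
For each $u\in U$, form a random chain $R_u$ of length $t$ by starting from
$(u)$ and repeatedly choosing an extension uniformly at random. This is
possible by Lemma~\ref{lem:extend}. The choices for different $u$ are
independent.

For $0\le j\le t$, let $\cP_j$ be the set of chains of length $j$ with root in
$U$. The \emph{weight} $\mu(P)$ of a chain $P\in\cP_j$ with root $u$ is the
probability that $R_u$ begins with $P$. The weight of a set of chains is the
sum of their weights. We use two properties.
\begin{itemize}
\item[(W1)] The chains in $\cP_j$ with a given root have total weight $1$. If
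$j<t$, the weight of $P\in\cP_j$ is the total weight of its extensions.
\item[(W2)] If $j<t$ and $P\in\cP_j$ ends at $v$, then each extension of $P$
has weight at most $\mu(P)/r(v)\le\mu(P)/\rho$.
\end{itemize}

Define
\[
 \Lambda_0=2D,\qquad
 \Lambda_j=2D\lambda(1-\delta)^{j-1}+\frac{4\lambda^2}{\delta}
 \quad(1\le j\le t).
\]
Then
\begin{equation}\label{eq:rec}
 \Lambda_j=(1-\delta)\Lambda_{j-1}+4\lambda^2\qquad(2\le j\le t).
\end{equation}
Since $4\lambda^2/\delta\le D/24$, the bounds \eqref{eq:tD} give
\begin{equation}\label{eq:Lambda}
 \Lambda_t\le\frac D{12},\qquad
 \sum_{i=0}^{t-1}\Lambda_i
 \le2D+\frac{2D\lambda}{\delta}+\frac{tD}{24}\le\frac{5D\lambda}{\delta}.
\end{equation}
Call level $j$ \emph{sparse} if, for every vertex $v$, the chains in $\cP_j$
that end in $N(v)$ have total weight at most $\Lambda_j$. Level $0$ is sparse
by \eqref{eq:U}. We shall show that every level is sparse. First we note that
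sparse levels make clashes rare.

\begin{lemma}\label{lem:clash}
Let $0\le j\le t$, and suppose that all levels below $j$ are sparse. Let $P$
be a chain of length at most $t$. Then the chains in $\cP_j$ having an arc
that clashes with an arc of $P$ have total weight at most $1/8$. Consequently,
the chains in $\cP_j$ that are incompatible with $P$ have total weight at most
$9/8$.
\end{lemma}

\begin{proof}
Fix an arc $v\to z$ of $P$ and an index $1\le i\le j$. By (W1), the chains in
$\cP_j$ whose $i$th arc clashes with $v\to z$ have the same total weight as
the chains $Q\in\cP_i$ whose last arc does so. For such a $Q$, the chain $Q^-$
ends in $N(v)\cup N(z)$, and $Q$ is its extension by the colour $\varphi(z)$.
By (W2), this weight is at most $2\Lambda_{i-1}/\rho$.

Summing over $i$ and over the arcs of $P$, and using \eqref{eq:Lambda} and
\eqref{eq:param}, gives at most
\[
 \frac{2t}{\rho}\cdot\frac{5D\lambda}{\delta}\le\frac18 .
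\]
The chains in $\cP_j$ with the same root as $P$ add weight at most $1$.
\end{proof}

For $1\le j\le t$, a \emph{$j$-bundle} is a set of chains in $\cP_j$ whose
last arcs all have the same colour and no two of which are compatible. For
example, the chains in $\cP_j$ ending at a given vertex form a $j$-bundle,
because their last arcs clash.

\begin{lemma}\label{lem:bundle}
For $1\le j\le t$, every $j$-bundle has weight at most $\Lambda_j/\Delta$.
Consequently, every level is sparse.
\end{lemma}

\begin{proof}
The chains in $\cP_j$ ending in $N(v)$ split into at most $\Delta$ bundles
according to their ends. So the bound for $j$-bundles implies that level $j$
is sparse. We prove the bound by induction on $j$.

Let $\cF$ be a nonempty $j$-bundle, and put
$\cE=\{P^-:P\in\cF\}\subseteq\cP_{j-1}$. All last arcs in $\cF$ have the same
colour, so each member of $\cE$ has exactly one extension in $\cF$. By
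Lemma~\ref{lem:merge},
\begin{equation}\label{eq:star}
 \text{any two compatible members of $\cE$ have adjacent ends.}
\end{equation}
For a vertex $x$, let $\cE_x$ be the set of members of $\cE$ ending at $x$,
and put $p(x)=\mu(\cE_x)$. By (W2),
\begin{equation}\label{eq:F}
 \mu(\cF)\le\sum_x\frac{p(x)}{r(x)} .
\end{equation}

Suppose first that $j=1$. Distinct chains of length $0$ are compatible, so by
\eqref{eq:star} the roots of the members of $\cE$ form a clique in $U$. By
\eqref{eq:U}, this clique has at most $D+2\le2D$ vertices. Hence
$\mu(\cF)\le2D/\rho\le\Lambda_1/\Delta$.

Now let $j\ge2$. By induction all levels below $j$ are sparse, so
Lemma~\ref{lem:clash} applies to $\cP_{j-1}$ and $\cP_{j-2}$. The ends of the
members of $\cE$ are coloured vertices. Call a vertex $x$ \emph{heavy} if
$p(x)>9/(4\rho)$, and \emph{light} otherwise.

\medskip\noindent
\emph{Step 1: the light vertices contribute at most $4\lambda^2/\Delta$ to
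\eqref{eq:F}.}
Fix $P\in\cE$, with end $v$. By \eqref{eq:star}, every member of $\cE$ ending
outside $N(v)$ is incompatible with $P$. These members have total weight at
most $9/8$, by Lemma~\ref{lem:clash}. There are at most $\Delta$ light
vertices in $N(v)$. Therefore
\[
 \sum_{x\text{ light}}\frac{p(x)}{r(x)}
 \le\frac1\rho\left(\frac98+\frac{9\Delta}{4\rho}\right)
 \le\frac{4\lambda}{\rho}=\frac{4\lambda^2}{\Delta}.
\]

\medskip\noindent
\emph{Step 2: heavy vertices of different colours are adjacent.}
Let $x$ and $y$ be heavy, with $\varphi(x)\ne\varphi(y)$. Give each pair
$(P,Q)\in\cE_x\times\cE_y$ the weight $\mu(P)\mu(Q)$. These pairs have total
weight $p(x)p(y)$. The last arcs of $P$ and $Q$ have different colours, so
they do not clash. Hence, if $P$ and $Q$ are incompatible, then $P$ is
incompatible with $Q^-$ or $Q$ is incompatible with $P^-$. This includes the
case of equal roots.

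Fix $P\in\cE_x$. By Lemma~\ref{lem:clash}, the chains in $\cP_{j-2}$ that are
incompatible with $P$ have total weight at most $9/8$. Each of them has at
most one extension ending at $y$. So by (W2), the chains $Q\in\cE_y$ for which
$Q^-$ is incompatible with $P$ have total weight at most $9/(8\rho)$. The same
holds with $x$ and $y$ exchanged. Thus the incompatible pairs have total
weight at most
\[
 \frac{9}{8\rho}\,p(x)+\frac{9}{8\rho}\,p(y)
 <\frac{p(y)}2\,p(x)+\frac{p(x)}2\,p(y)=p(x)p(y).
\]
Some pair is therefore compatible, and $xy\in E(G)$ by \eqref{eq:star}.

\medskip\noindent
\emph{Step 3: the heavy vertices contribute at most
$(1-\delta)\Lambda_{j-1}/\Delta$ to \eqref{eq:F}.}
Let $m$ be the number of colours on heavy vertices; we may assume that
$m\ge1$. By Step~2, every heavy vertex $x$ lies in a clique of order $m$.
Hence $r(x)\ge m/(1-\delta)$ by \eqref{eq:r}.

Fix one of the $m$ colours, and consider the members of $\cE$ whose ends have
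that colour. No two of these ends are adjacent, so by \eqref{eq:star} no two
of these chains are compatible. Thus they form a $(j-1)$-bundle, which has
weight at most $\Lambda_{j-1}/\Delta$ by induction. Summing over the $m$
colours gives
\[
 \sum_{x\text{ heavy}}\frac{p(x)}{r(x)}
 \le\frac{1-\delta}{m}\cdot m\cdot\frac{\Lambda_{j-1}}{\Delta}.
\]

Steps~1 and~3, together with \eqref{eq:F} and \eqref{eq:rec}, give
$\mu(\cF)\le\Lambda_j/\Delta$.
\end{proof}

\section{Moving the holes apart}\label{sec:select}

\begin{lemma}\label{lem:select}
Let $\varphi$ be a maximum partial colouring, and let $U$ be a set of its
holes satisfying \eqref{eq:U}. Then there are pairwise compatible chains, one
rooted at each vertex of $U$, such that for every vertex $v$ at most $D$ of
them end in $N(v)$.
\end{lemma}

\begin{proof}
We use the independent random chains $R_u$ of Section~\ref{sec:spread}. Call
$S\subseteq U$ \emph{good} if the chains $R_u$ with $u\in S$ are pairwise
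compatible and, for every vertex $v$, at most $D$ of them end in $N(v)$.
Subsets of good sets are good. Let $Z(S)$ be the probability that $S$ is good,
so that $Z(\varnothing)=1$. We prove by induction on $|S|$ that
\begin{equation}\label{eq:Z}
 Z(S)\ge\tfrac12\,Z(S\setminus\{u\})\qquad\text{for all }u\in S.
\end{equation}
This gives $Z(U)>0$, as required.

Put $S'=S\setminus\{u\}$. By induction, $Z(S'\setminus T)\le2^{|T|}Z(S')$ for
every $T\subseteq S'$. If $S'$ is good and $S$ is not, then one of the
following two events occurs.

\smallskip
(i) For some $u'\in S'$, the chains $R_u$ and $R_{u'}$ are incompatible, and
$S'\setminus\{u'\}$ is good.

These two chains have different roots, so they must contain clashing arcs.
Every level is sparse by Lemma~\ref{lem:bundle}. Conditioning on $R_u$ and
applying Lemma~\ref{lem:clash} with $j=t$ gives
\[
 \sum_{u'\in S'}\PP(R_u\text{ and }R_{u'}\text{ are incompatible})\le\frac18 .
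\]
Whether $S'\setminus\{u'\}$ is good is independent of $(R_u,R_{u'})$. So event
(i) has probability at most $\frac18\cdot2Z(S')=\frac14Z(S')$.

\smallskip
(ii) For some vertex $v$ and some $T\subseteq S'$ with $|T|=D$, the chains
rooted in $T\cup\{u\}$ all end in $N(v)$, and $S'\setminus T$ is good.

For $y\in U$, let $\pi_y(v)$ be the probability that $R_y$ ends in $N(v)$. The
end of $R_u$ has at most $\Delta$ neighbours, so $\sum_v\pi_u(v)\le\Delta$.
Level $t$ is sparse, so $\sum_{y\in U}\pi_y(v)\le D/12$ for every $v$, by
\eqref{eq:Lambda}. Using independence and $D!\ge(D/e)^D$, we see that event
(ii) has probability at most
\begin{align*}
 \sum_v\pi_u(v)\sum_{\substack{T\subseteq S'\\|T|=D}}
   \Bigl(\prod_{y\in T}\pi_y(v)\Bigr)\,2^DZ(S')
 &\le\Delta\,\frac{(D/12)^D}{D!}\,2^DZ(S')\\
 &\le\Delta\left(\frac e6\right)^DZ(S')\le\frac14Z(S').
\end{align*}
The last step uses $e/6<1/2$ and $2^D\ge4\Delta$.

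\smallskip
Hence $Z(S')-Z(S)\le\frac12Z(S')$, which is \eqref{eq:Z}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Consider all pairs $(\varphi,W)$ in which $\varphi$ is a maximum partial
colouring, $W$ is a set of holes of $\varphi$, and every vertex of $G$ has at
most $D$ neighbours in $W$. Such pairs exist, since $W$ may be empty. Choose
one with $|W|$ as large as possible.

Suppose that $\varphi$ has a hole $u\notin W$. Then $U=W\cup\{u\}$ satisfies
\eqref{eq:U}. Shift the chains given by Lemma~\ref{lem:select}. By
Lemma~\ref{lem:shift}, the result is a maximum partial colouring in which the
ends of these chains are $|W|+1$ distinct holes. Every vertex has at most $D$
neighbours among them. This contradicts the choice of $(\varphi,W)$.

So $W$ contains every hole of $\varphi$. The graph $G[W]$ has maximum degree
at most $D$, and we colour it greedily with $D+1$ new colours.
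\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\begin{lemma}\label{lem:global}
Let $\Delta$ be a sufficiently large integer, let $w\ge1$, and put
$\varepsilon=10\,\Delta^{3/4}\log^{1/4}\Delta$. Every graph $G$ with maximum
degree at most $\Delta$ and clique number at most $w$ satisfies
$\chi(G)\le(\Delta+w)/2+\varepsilon$.
\end{lemma}

\begin{proof}
If $w+\varepsilon>\Delta$, this follows from $\chi(G)\le\Delta+1$. Otherwise
we apply Proposition~\ref{prop:main} with $\rho=w+\varepsilon$ and
$\delta=\varepsilon/\rho$. We have
$\lambda\le\Delta/\varepsilon\le\Delta^{1/4}$, so $6+\log\lambda\le\log\Delta$.
By \eqref{eq:tD} and the definition of $D$,
\[
 t\le\frac{\rho\log\Delta}{\varepsilon},\qquad
 \frac{96\Delta}{\varepsilon}\le D\le\frac{97\Delta^2}{\rho\varepsilon}.
\]
Thus $2^D\ge4\Delta$. Since $\varepsilon\le\rho\le\Delta$, both $t$ and $D$
are $o(\varepsilon)$, uniformly in $w$. Moreover,
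\[
 80\,tD\lambda\le\frac{7760\,\Delta^3\log\Delta}{\varepsilon^2\rho}
 \le\frac{7760\,\Delta^3\log\Delta}{\varepsilon^3}
 \le\varepsilon=\delta\rho ,
\]
so \eqref{eq:param} holds. Take $q=\lceil(\Delta+\rho+t)/2\rceil$. Then
$r(v)\ge\rho$ and $\omega(v)\le w=(1-\delta)\rho$ for all $v$, so \eqref{eq:r}
holds. Hence
\[
 \chi(G)\le q+D+1\le\frac{\Delta+w}2+\frac\varepsilon2+o(\varepsilon).\qedhere
\]
\end{proof}

To express the error in terms of $k$ we use King's theorem \cite{KingHit}:
\emph{every graph $G$ with $\omega(G)>\frac23(\Delta(G)+1)$ has a stable set
that meets every maximum clique.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $f(y)=y^{3/4}\log^{1/4}(y+2)$. By Lemma~\ref{lem:global}, and by the
greedy bound for small $\Delta$, there is a constant $C'$ such that
\begin{equation}\label{eq:allDelta}
 \chi(G)\le\frac{\Delta+1+w}{2}+C'f(\Delta)
\end{equation}
for all positive integers $\Delta,w$ and all graphs $G$ with
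$\Delta(G)\le\Delta$ and $\omega(G)\le w$.

For $k=0$ the theorem is the greedy bound, so fix $k\ge1$. We prove by
induction on the integer $\Delta\ge k$ that every graph $G$ with
$\Delta(G)\le\Delta$ and $\omega(G)\le w:=\Delta+1-k$ satisfies
\[
 \chi(G)\le\Delta+1-\frac k2+C'f(3k).
\]
Since $f(3k)\le3f(k)$, this gives the theorem with $C=3C'$.

If $\Delta<3k$, the bound follows from \eqref{eq:allDelta}. If $\Delta\ge3k$,
then $w>\frac23(\Delta+1)$. So there is a stable set meeting every clique of
order $w$: use King's theorem if $\omega(G)=w$, and the empty set otherwise.
Extend it to a maximal stable set $I$. Then $G-I$ has maximum degree at most
$\Delta-1$ and clique number at most $w-1$. Apply the induction hypothesis to
$G-I$, and use one more colour for $I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeta}]
The right side of \eqref{eq:zeta} is $\lceil\Delta+1-\zeta k\rceil$, where
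$k=\Delta+1-\omega$. Theorem~\ref{thm:main} gives this bound when
$k\ge k_0(\zeta)$. If $k<k_0(\zeta)$ and $\Delta$ is large, then
$\omega\ge(1-\varepsilon_0)\Delta$. In that case Reed's theorem, quoted in the
introduction, gives the stronger bound \eqref{eq:reed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Proposition~\ref{prop:main} with $\rho=5\,\Delta^{6/7}\log^{1/7}\Delta$
and $\delta=\rho/(2\Delta)=1/(2\lambda)$. Then
$5^7\lambda^7\log\Delta=\Delta$. For large $\Delta$ we have
$t\le2\lambda\log\Delta$ and $192\lambda^3\le D\le194\lambda^3$. Thus
$2^D\ge4\Delta$, and both $t$ and $D$ are $o(\rho)$. Since $2\cdot31040<5^7$,
\[
 80\,tD\lambda\le31040\,\lambda^5\log\Delta
 \le\frac{\Delta}{2\lambda^2}=\delta\rho ,
\]
so \eqref{eq:param} holds.

Put $\gamma=\max_v(d(v)+\omega(v))$ and $q=\lceil(\gamma+\rho+t)/2\rceil$.
Then $r(v)\ge\omega(v)+\rho$. Since $\omega(v)+\rho\le2\Delta$,
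\[
 \frac{\omega(v)}{r(v)}\le1-\frac{\rho}{\omega(v)+\rho}\le1-\delta .
\]
So \eqref{eq:r} holds, and $\chi(G)\le q+D+1\le\gamma/2+\rho$.
\end{proof}

\section{Concluding remarks}

\subsection*{Strong edge-colouring}
Let $G$ have maximum degree $\Delta$. Its strong chromatic index $\chi'_s(G)$
is the chromatic number of the square $L(G)^2$ of its line graph. Erd\H{o}s
and Ne\v{s}et\v{r}il conjectured that $\chi'_s(G)\le\frac54\Delta^2$, and the
bound $1.772\Delta^2$ was proved for large $\Delta$ in \cite{HJK}. The graph
$L(G)^2$ has maximum degree at most $2\Delta^2$. Faron and Postle \cite{FP}
proved that its clique number is at most $\frac43\Delta^2$. So
Theorem~\ref{thm:main} gives
\[
 \chi'_s(G)\le\left(\tfrac53+o(1)\right)\Delta^2 .
\]
With the sharp clique bound $\frac54\Delta^2$ from the recent preprint
\cite{FGST}, the constant becomes $\frac{13}8$. There are other recent
preprints on this problem \cite{Flag,Halfway}, whose bounds we have not been
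able to compare with these, so we claim no priority for this application.

\subsection*{Limits of the method}
The last step of the proof uses $D+1$ colours that have been withheld from
every vertex. Such a reserve need not exist for arbitrary lists, so our
argument does not give the list version of Theorem~\ref{thm:main}. We have no
reason to think that the exponent $3/4$ is optimal, since Reed's conjecture
predicts a bounded error.

\begin{thebibliography}{99}

\bibitem{BPP} M. Bonamy, T. Perrett and L. Postle, Colouring graphs with
sparse neighbourhoods: bounds and applications, \emph{J. Combin. Theory Ser.
B} 155 (2022).

\bibitem{BK} O. V. Borodin and A. V. Kostochka, On an upper bound of a graph's
chromatic number, depending on the graph's degree and density, \emph{J. Combin.
Theory Ser. B} 23 (1977).

\bibitem{Brooks} R. L. Brooks, On colouring the nodes of a network,
\emph{Proc. Cambridge Philos. Soc.} 37 (1941).

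\bibitem{Chen} L. Chen, The Borodin--Kostochka inequality from degree 750,
arXiv:2611.05423.

\bibitem{DKPS} E. Davies, R. J. Kang, F. Pirot and J.-S. Sereni, Graph
structure via local occupancy, arXiv:2003.14361.

\bibitem{DP} M. Delcourt and L. Postle, On the list coloring version of Reed's
conjecture, \emph{Electron. Notes Discrete Math.} 61 (2017).

\bibitem{Faj} S. Fajtlowicz, On the size of independent sets in graphs,
\emph{Congr. Numer.} 21 (1978).

\bibitem{FP} M. Faron and L. Postle, On the clique number of the square of a
line graph and its relation to maximum degree of the line graph, \emph{J. Graph
Theory} 92 (2019).

\bibitem{HJK} E. Hurley, R. de Joannis de Verclos and R. J. Kang, An improved
procedure for colouring graphs of bounded local density, \emph{Adv. Comb.}
2022:7.

\bibitem{KP} T. Kelly and L. Postle, A local epsilon version of Reed's
conjecture, \emph{J. Combin. Theory Ser. B} 141 (2020).

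\bibitem{KingThesis} A. D. King, \emph{Claw-free graphs and two conjectures on
omega, Delta, and chi}, PhD thesis, McGill University, 2009.

\bibitem{KingHit} A. D. King, Hitting all maximum cliques with a stable set
using lopsided independent transversals, \emph{J. Graph Theory} 67 (2011).

\bibitem{KR} A. D. King and B. A. Reed, A short proof that $\chi$ can be
bounded $\varepsilon$ away from $\Delta+1$ toward $\omega$, \emph{J. Graph
Theory} 81 (2016).

\bibitem{MR} M. Molloy and B. Reed, \emph{Graph Colouring and the
Probabilistic Method}, Springer, 2002.

\bibitem{Reed98} B. Reed, $\omega$, $\Delta$, and $\chi$, \emph{J. Graph
Theory} 27 (1998).

\bibitem{Reed99} B. Reed, A strengthening of Brooks' theorem, \emph{J. Combin.
Theory Ser. B} 76 (1999).

\bibitem{Ros} M. Rosenfeld, Another approach to non-repetitive colorings of
graphs of bounded degree, \emph{Electron. J. Combin.} 27 (2020).

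\bibitem{WW} I. M. Wanless and D. R. Wood, A general framework for hypergraph
coloring, \emph{SIAM J. Discrete Math.} 36 (2022).

\bibitem{FGST} \emph{The proof of the Faudree--Gy\'arf\'as--Schelp--Tuza
conjecture}, preprint, arXiv:2611.38638.

\bibitem{Flag} \emph{An improved bound on the strong chromatic index via local
flag algebras}, preprint, arXiv:2611.22031.

\bibitem{Halfway} \emph{Halfway to the Erd\H{o}s--Ne\v{s}et\v{r}il
conjecture?}, preprint, November 2026, Zenodo record 24545027.

\end{thebibliography}
\end{document}
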